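\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tV}{\tilde{V}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Multilevel edge limits of random matrix corners processes with arbitrary spikes}
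\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limits at the upper spectral edge of the Gaussian $\beta$-corners process perturbed by a diagonal matrix, for every $\beta>0$. Nothing is assumed about the rank or the entries of the perturbation, and the distance between the observed levels may grow with the dimension. The limits are Markov chains of point configurations indexed by infinite-dimensional simplices. The largest eigenvalues converge to the Airy$_\beta$ point process if and only if a Lindeberg-type condition holds.
\end{abstract}

\section{Introduction}

Let $G$ be an $n\times n$ GOE, GUE or GSE matrix with $\ee|G_{ij}|^2=1$ for $i\neq j$, and let $A=\mathrm{diag}(a_1,\dots,a_n)$. Write $\lambda^{(m)}_1>\dots>\lambda^{(m)}_m$ for the eigenvalues of the top left $m\times m$ corner of $G+A$, and set $\theta=\beta/2$. Level $m+1$ is obtained from level $m$ by solving
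\begin{equation}\label{eqn:secular}
\lambda-a_{m+1}-g+\sum_{i=1}^m\frac{z_i}{\lambda_i^{(m)}-\lambda}=0
\end{equation}
for $\lambda$. Here $g$ is a centered Gaussian of variance $1/\theta$, the $z_i$ have density proportional to $x^{\theta-1}\e^{-\theta x}$ on $(0,\infty)$, and these variables are independent and sampled afresh at each step. Started from the empty level $m=0$, the recursion makes sense for every $\beta>0$. It defines the perturbed $\beta$-corners process of Petrov and Xu \cite{PX}. For $A=0$ it is the process of \cite{GS}, whose $m$th level is the Gaussian $\beta$-ensemble (G$\beta$E).

Landon and Stojimirovic \cite{LS} found the joint edge limit of the levels $N,\dots,N+K$ when
\begin{equation}\label{eqn:LS}
a_1=\dots=a_N=0,\qquad a_{N+k}=N^{1/2}+\alpha_kN^{1/6},\quad 1\le k\le K,
\end{equation}
with $K$ and $\alpha_1,\dots,\alpha_K$ fixed. This is the critical window of the Baik--Ben Arous--P\'ech\'e (BBP) transition \cite{BBP,Peche}. In this paper we remove all restrictions on $A$ and allow the number of levels to grow.

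We first describe the result for the single level $n$. Define $u>\max_k a_k$, $\sigma>0$ and $E_n$ by
\begin{equation}\label{eqn:canonical}
\sum_{k=1}^n\frac{1}{(u-a_k)^2}=1,\qquad \sigma^3=\sum_{k=1}^n\frac{1}{(u-a_k)^3},\qquad E_n=u+\sum_{k=1}^n\frac{1}{u-a_k}.
\end{equation}
For $A=0$ these are the familiar $E_n=2n^{1/2}$ and $\sigma=n^{-1/6}$. The numbers $\eps_k=1/(\sigma(u-a_k))$ satisfy $\sum_k\eps_k^3=1$. After sorting them and appending zeros we get a point of the compact simplex
\[
\Big\{\eps_1\ge\eps_2\ge\dots\ge0:\ \sum_k\eps_k^3\le1\Big\}
\]
with the product topology. We prove that whenever this point converges, so do the rescaled eigenvalues $(\lambda_i^{(n)}-E_n)/\sigma$, and that the limit law depends only on the limit point.

The origin of the simplex gives the Airy$_\beta$ point process, and no other point does. Points with finitely many nonzero coordinates give the critical BBP laws if $\sum\eps_k^3<1$, and the finite Gaussian ensembles describing outliers if $\sum\eps_k^3=1$. The remaining points describe edges at which infinitely many spikes are felt. The situation resembles that of triangular arrays of independent random variables, with the cubes $\eps_k^3$ in the role of the variances.

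\subsection{Statement of main result}

\subsubsection{Definition of processes}\label{sec:def}

It is convenient to allow any $u>\max_ka_k$ and $\sigma>0$. We call the choice \eqref{eqn:canonical} \emph{canonical} for the level $n$. Set
\begin{equation}\label{eqn:scaling}
\eps_k=\frac{1}{\sigma(u-a_k)},\quad E_m=u+\sum_{k\le m}\frac{1}{u-a_k},\quad \kappa_m=\frac1{\sigma^{2}}-\sum_{k\le m}\eps_k^2,\quad x_i^{(m)}=\frac{\lambda_i^{(m)}-E_m}{\sigma},
\end{equation}
and $x_i^{(m)}=-\infty$ for $i>m$. The canonical choice is the one with $\kappa_n=0$ and $\sum_{k\le n}\eps_k^3=1$.

We encode configurations by their Stieltjes transforms. Let $\cH$ be the set of functions on the upper half plane $\hh$ of the form
\begin{equation}\label{eqn:state}
V(\zeta)=b\zeta+c+\sum_i\Big(\frac{1}{x_i-\zeta}-\frac{x_i}{1+x_i^2}\Big),\qquad b\ge0,\quad c\in\rr,\quad \sum_i\frac1{1+x_i^2}<\infty,
\end{equation}
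with the topology of locally uniform convergence. The \emph{poles} $x_i\in\rr$ form a finite or countable multiset. When they are bounded above we list them as $x_1\ge x_2\ge\cdots$, padding a finite list with $-\infty$. With $g$ and $z_i$ as in \eqref{eqn:secular} and $\eps\ge0$, define
\begin{equation}\label{eqn:step}
\tV(\zeta)=V(\zeta)+\sqrt b\,g+\sum_i\frac{z_i-1}{x_i-\zeta},\qquad V^{\eps}(\zeta)=V(\zeta+\eps)-\frac{\eps\tV'(\zeta+\eps)}{1+\eps\tV(\zeta+\eps)} ,
\end{equation}
where $V^\eps=V$ if $V$ is constant. Let $Q_\eps F(V)=\ee F(V^\eps)$. We will see that the $Q_\eps$ are commuting Markov kernels on $\cH$. For a finite multiset $B\subset(0,\infty)$ write
\[
Q_B=\prod_{\eps\in B}Q_\eps,\qquad p_j(B)=\sum_{\eps\in B}\eps^j .
\]

The functions
\begin{equation}\label{eqn:Vm}
V^{(m)}(\zeta)=\sigma^2\zeta+\sigma(E_m-u)+\sum_{i=1}^m\frac{1}{x_i^{(m)}-\zeta}
\end{equation}
form a Markov chain started from $\sigma^2\zeta$, whose $m$th step has kernel $Q_{\eps_m}$. Indeed, with $\lambda=E_m+\sigma\zeta$ and $g$ replaced by $-g$, equation \eqref{eqn:secular} reads $1+\eps_{m+1}\tV^{(m)}(\zeta)=0$. Subtracting the logarithmic derivative of the left side replaces the old poles by the solutions. The shift in \eqref{eqn:step} accounts for $E_{m+1}-E_m=\sigma\eps_{m+1}$.

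For $\kappa\ge0$ with $\tau=\kappa+p_2(B)>0$, let $\mu_{\kappa,B}$ be the law obtained by applying $Q_B$ to the state $\zeta/\tau$. Thus $V^{(m)}$ has law $\mu_{\kappa_m,\{\eps_1,\dots,\eps_m\}}$ when $\kappa_m\geq 0$, and every $\mu_{\kappa,B}$ arises in this way.

Our limits are indexed by the spaces
\[
\Omega=\Big\{(\kappa,s,\eps):\kappa\ge0,\ \sum_k\eps_k^3\le s,\ \kappa+s>0\Big\},\qquad \Gamma=\Big\{(t,\eps):\sum_k\eps_k^2\le t\Big\},
\]
where $\eps=(\eps_1\ge\eps_2\ge\dots\ge0)$ and the topology is the product topology. For $\omega=(\kappa,s,\eps)\in\Omega$ we put $\gamma=s-\sum_k\eps_k^3$. We identify $(\kappa,B)$ with $(\kappa,p_3(B),B)\in\Omega$ and $B$ with $(p_2(B),B)\in\Gamma$. These \emph{finite} parameters are dense. The following proposition defines the limiting objects and is proven in Sections \ref{sec:limit} and \ref{sec:prelimit}.

\begin{prop}\label{prop:exist}
Let $\beta>0$.
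\begin{enumerate}
\item[(i)] The kernels $Q_B$ extend uniquely to sub-Markov kernels $Q_\eta$, $\eta\in\Gamma$, such that $\eta\mapsto Q_\eta F$ is continuous from $\Gamma$ to $C_0(\cH)$ for each $F\in C_0(\cH)$.
\item[(ii)] The laws $\mu_{\kappa,B}$ extend uniquely to a weakly continuous family of probability measures $\mu_\omega$, $\omega\in\Omega$.
\item[(iii)] Under $\mu_\omega$ the poles are almost surely bounded above. There are infinitely many of them if $\gamma>0$, and as many as there are nonzero $\eps_k$ if $\gamma=0$.
\end{enumerate}
\end{prop}

\subsubsection{Statement of main result}

Fix $r\ge0$. The levels $n_0\le n_1\le\dots\le n_r=n$, the entries $a_k$ and the pair $(u,\sigma)$ may all depend on a parameter $N\to\infty$. Let
\[
B_0=\{\eps_k:k\le n_0\},\qquad B_j=\{\eps_k:n_{j-1}<k\le n_j\},\quad 1\le j\le r .
\]

\begin{thm}\label{thm:main}
Let $\beta>0$. Suppose that $\kappa_n\ge0$, that $\liminf_N\sum_{k\le n}\eps_k^3>0$, and that
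\[
(\kappa_{n_0},B_0)\to\omega\ \text{ in }\Omega,\qquad B_j\to\eta_j\ \text{ in }\Gamma\quad(1\le j\le r).
\]
Then the Markov chain $V_0,\dots,V_r$ with initial law $\mu_\omega$ and kernels $Q_{\eta_1},\dots,Q_{\eta_r}$ loses no mass, and the poles of each $V_j$ are bounded above. The array $(x_i^{(n_j)})_{i\ge1,\,0\le j\le r}$ converges to the array of ordered poles of $V_0,\dots,V_r$, in the sense of finite dimensional distributions on $[-\infty,\infty)$.
\end{thm}

With the canonical normalization, compactness disposes of the hypotheses.

\begin{cor}\label{cor:all}
Let the $a_k$ and the levels be arbitrary, and let $(u,\sigma)$ be canonical for $n=n_r\geq 1$. Every subsequence has a further subsequence along which, for some $0\le j_*\le r$, Theorem \ref{thm:main} applies to the levels $n_{j_*},\dots,n_r$, while $x_1^{(n_j)}\to-\infty$ in probability for $j<j_*$. The limit of $x_1^{(n)}$ is almost surely finite.
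\end{cor}

By the Airy$_\beta$ point process we mean the limit of $(n^{1/6}(\lambda_i^{(n)}-2n^{1/2}))_{i\ge1}$ when $A=0$ \cite{RRV}. This is the opposite sign convention to that of \cite{LS}. We can identify its domain of attraction exactly.

\begin{thm}\label{thm:airy}
Let $\beta>0$, let $n$ and $A$ depend arbitrarily on $N$, and let $u$ be as in \eqref{eqn:canonical}. There exist deterministic $E'\in\rr$ and $\sigma'>0$, depending on $N$, such that $((\lambda_i^{(n)}-E')/\sigma')_{i\geq 1}$ converges in finite dimensional distributions to the Airy$_\beta$ point process if and only if
\begin{equation}\label{eqn:lindeberg}
\frac{\max_k\,(u-a_k)^{-3}}{\sum_k(u-a_k)^{-3}}\longrightarrow0 .
\end{equation}
In that case one may take $E'=E_n$ and $\sigma'=\sigma$ from \eqref{eqn:canonical}.
\end{thm}

For instance, \eqref{eqn:lindeberg} holds whenever the multiplicity of the largest entry of $A$ tends to infinity. Since level $n$ is distributed as Dyson Brownian motion at time $1$ started from $(a_k)$, these results also cover that process with arbitrary initial data.

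To recover the convergence in \cite[Theorem 1.2]{LS}, consider \eqref{eqn:LS} with $n_0=N$, $\sigma=N^{-1/6}$ and $u=N^{1/2}+c_0N^{1/6}$ for a large constant $c_0$. Then $\omega=(2c_0,1,0)$ and $\eps_{N+k}=1/(c_0-\alpha_k)$. In this same scaling $K$ and the $\alpha_k$ may now depend on $N$. Theorem \ref{thm:main} applies along subsequences as long as $\max_k\alpha_k$ and $\sum_k(1+|\alpha_k|)^{-2}$ stay bounded above, and Corollary \ref{cor:all} covers all other cases.

Unperturbed levels are the case $\alpha_k=-N^{1/3}$, and $tN^{2/3}$ of them give the kernel $Q_{(t,0)}$. By \cite{GXZ}, the resulting process is the Airy$_\beta$ line ensemble, up to a deterministic change of coordinates. The general kernel $Q_{(t,\eps)}$ combines this evolution with finitely or infinitely many critical steps. We thereby obtain a BBP perturbation of the Airy$_\beta$ line ensemble, a problem raised in \cite{PX}.

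We now comment on the proofs. Truncating the sum in \eqref{eqn:secular}, as in \cite{LS}, requires rigidity of the perturbed particles, and this is not available for general $A$. We use a replacement argument instead. Because the kernels commute, any one spike can be treated as the last. A single step moves $V$ by a bounded amount, so on compactly supported test functions $Q_\eps$ has an expansion in $\eps$ that is uniform over all states. The term of order $\eps$ vanishes, and the term of order $\eps^2$ cancels exactly against the change in the initial state $\zeta/\tau$. Small spikes therefore matter only through $\sum\eps_k^3$. Applied with a larger value of $u$, the same estimate acts as a local law and gives tightness.

Some questions are not settled here. We do not prove convergence in path space, nor that distinct nonzero points of the simplex always give distinct laws. The levels $j<j_*$ in Corollary \ref{cor:all} have limits in their own normalizations, but we do not study their joint law with the higher levels.

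\subsection{Relation to other work}

The closest work is \cite{LS}, from which we take the problem and the description of the limit by an iterated secular equation. For one critical spike that description is due to Bykhovskaya, Gorin and Sodin \cite{BGS}; see \cite{BWZ} for higher rank and \cite{NV} for the bulk. The finite rank critical laws were constructed through random operators by Bloemendal and Vir\'ag \cite{BV1,BV2}. At $\beta=2$, determinantal methods give the multilevel finite rank limit \cite{BW} and Airy line ensembles with finitely or infinitely many parameters \cite{AFM,BP,Dim}.

Tracy--Widom fluctuations for perturbations of growing or full rank are known under various regularity assumptions on $A$. See \cite{Peche,Shch,CP,Rah} for $\beta=2$, and \cite{LeeS,LY,AdH,AgH} for other values of $\beta$. Most recently, Huang, Xu and Xu \cite{HXX} proved convergence in path space to the Airy$_\beta$ line ensemble for all $\beta>0$, for several dynamics with general initial data, provided that the limiting density has a regular square root edge. Their topology is stronger than ours and their class of dynamics is wider. On the other hand, we need no limiting density, our condition \eqref{eqn:lindeberg} is necessary as well as sufficient, and we find the limits when it fails.

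The space $\cH$ is the space of particle-generated Nevanlinna functions of Huang and Zhang \cite{HZ}, also used in \cite{BH}. The semigroup $Q_{(t,0)}$ is a form of infinite-dimensional Dyson Brownian motion. Assiotis and Li \cite{AL} construct such dynamics from general initial data for $\beta=2$, and from regular bulk data for $\beta\ge1$. Our replacement scheme follows Trotter's operator version \cite{Tro} of Lindeberg's proof of the central limit theorem. The parameter spaces are modelled on those for ergodic measures on corners processes \cite{AN}. The idea of detecting a particle through a derivative of the Stieltjes transform appears in \cite{HX}.

\section{Preliminaries}\label{sec:prelim}

A holomorphic map $V:\hh\to\hh\cup\rr$ is called a Nevanlinna function. It has a unique representation
\[
V(\zeta)=c+\int\frac{1+x\zeta}{x-\zeta}\,\nu(\dd x)
\]
with $c\in\rr$ and $\nu$ a finite measure on the circle $\rr\cup\{\infty\}$. Locally uniform convergence is equivalent to convergence of $c$ together with weak convergence of $\nu$. For $\zeta$ in a compact set $K\subset\hh$,
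\begin{equation}\label{eqn:nev}
C_K^{-1}|V(\ii)|\le|V(\zeta)|\le C_K|V(\ii)|,\qquad |V'(\zeta)|\le\frac{\Im V(\zeta)}{\Im\zeta}\le C_K\Im V(\ii).
\end{equation}
The function \eqref{eqn:state} has $\nu=b\delta_\infty+\sum_i(1+x_i^2)^{-1}\delta_{x_i}$. It follows that $\cH$ is closed among Nevanlinna functions, that the sets $\{|V(\ii)|\le R\}$ are compact, and that convergence in $\cH$ implies vague convergence of the poles. The set $\cH_0$ of states with $b>0$ and a finite nonempty set of simple poles is dense. We extend all functions by $V(\bar\zeta)=\overline{V(\zeta)}$.

The series in \eqref{eqn:step} converges almost surely, and $\tV$ is a Nevanlinna function with mean $V$. It is nonconstant if $V$ is. For $q\ge2$, the joint cumulant of $\tV(\zeta_1),\dots,\tV(\zeta_q)$ is
\begin{equation}\label{eqn:cumulant}
\frac{(q-1)!}{\theta^{q-1}}\Big(b\mathbf 1_{\{q=2\}}+\sum_i\prod_{l=1}^q\frac{1}{x_i-\zeta_l}\Big)=\frac{(q-1)!}{\theta^{q-1}}\,V[\zeta_1,\dots,\zeta_q],
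\end{equation}
where the brackets denote a divided difference. Call the values at $\ii$ of a function and its derivatives, together with their complex conjugates, its \emph{jet}. Differentiating \eqref{eqn:cumulant} at $\zeta_l=\pm\ii$ shows that every mixed moment of the jet of $\tV$ is a fixed polynomial in the jet of $V$.

The next three lemmas are proven in Appendix \ref{app:prelim}.

\begin{lem}\label{lem:feller}
Almost surely $V^\eps\in\cH$, and the law of $V^\eps$ is jointly continuous in $(\eps,V)\in[0,\infty)\times\cH$. For $F\in C_0(\cH)$, the map $\eps\mapsto Q_\eps F$ is continuous from $[0,\infty)$ to $C_0(\cH)$.
\end{lem}

\begin{lem}\label{lem:commute}
The kernels $Q_\eps$ commute with each other and with the translations $V\mapsto V(\cdot+d)$, $d\in\rr$.
\end{lem}

\begin{lem}\label{lem:conc}
For all $n$, $A$ and $y\ge0$ we have $\pp[\lambda_1^{(n)}>\mathrm{med}(\lambda_1^{(n)})+y]\le\e^{-\theta y^2/2}$, where $\mathrm{med}$ denotes the median.
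\end{lem}

We use two facts about the G$\beta$E eigenvalues $\lambda_1>\dots>\lambda_M$, both valid for all $\beta>0$. The first is rigidity \cite[Theorem 2.4]{BEY}: for any $\delta>0$, with probability tending to one, each $M^{-1/2}\lambda_i$ lies within $M^{-2/3+\delta}\min(i,M+1-i)^{-1/3}$ of the corresponding quantile of the semicircle law. Hence, if $y_M$ are complex numbers converging to a real $y>2$, then
\begin{equation}\label{eqn:lln}
m_M(y_M):=\frac1M\sum_{i=1}^M\frac{1}{M^{-1/2}\lambda_i-y_M}=\msc(y_M)+o_\pp(M^{-1/2}),
\end{equation}
where $\msc(y)=(-y+\sqrt{y^2-4})/2$. The second is that the top point $\mathrm{TW}_\beta$ of the Airy$_\beta$ point process satisfies \cite[Theorem 1.3]{RRV}
\begin{equation}\label{eqn:TWtail}
\pp[\mathrm{TW}_\beta>y]=\exp\big(-\tfrac23\beta y^{3/2}(1+o(1))\big),\qquad y\to\infty.
\end{equation}
Lemma \ref{lem:conc} and \eqref{eqn:TWtail} are needed only for the necessity of \eqref{eqn:lindeberg}.

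\subsection{Notation}

We write $\|F\|$ for the supremum norm on $\cH$, and $\mu F=\int F\,\dd\mu$. Let $\cC$ be the set of functions
\[
F(V)=\phi\big(V(\ii),V'(\ii),\dots,V^{(m)}(\ii)\big),
\]
where $m\ge0$, the superscripts here denote derivatives, and $\phi$ is smooth on $\cc^{m+1}$ and vanishes when its first argument is large. By the Stone--Weierstrass theorem, $\cC$ is dense in $C_0(\cH)$. Constants $C_F$ depend only on $F$ and $\beta$. The linear states are denoted by $L_{\tau,d}(\zeta)=(\zeta+d)/\tau$, and $\id=L_{1,0}$. Unions of multisets add multiplicities. We write $o_\pp(1)$ for a quantity tending to zero in probability.

\section{Limiting process}\label{sec:limit}

\subsection{Approximation}

All of our estimates come from the following expansion of one step.

\begin{lem}\label{lem:expand}
For $F\in\cC$ there are $\cL_2F,\cL_3F\in\cC$ such that for $0\le\eps\le1$,
\begin{equation}\label{eqn:expand}
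\|Q_\eps F-F-\eps^2\cL_2F-\eps^3\cL_3F\|\le C_F\eps^4 .
\end{equation}
If the function $\phi$ defining $F$ is constant near the jet of $V$, then $\cL_3F(V)=0$.
\end{lem}

\begin{proof}
Since $|\eps\tV'|\le\Im(1+\eps\tV)$ on the line $\Im\zeta=1$, we have the deterministic bound
\begin{equation}\label{eqn:bounded}
|V^\eps(\ii)-V(\ii+\eps)|\le1 .
\end{equation}
By \eqref{eqn:nev} there is therefore an $R=R(F)$ such that $F(V^\eps)=0$ for all $\eps\in[0,1]$ whenever $|V(\ii)|>R$.

Suppose now that $|V(\ii)|\le R$. By \eqref{eqn:cumulant}, each moment of $Z=1+|\tV(\ii)|$ is bounded uniformly in $V$. On a small neighborhood of the segment $[\ii,\ii+1]$, every derivative of $\tV$ is $O(Z)$. On the event $\{\eps Z\le c\}$, with $c>0$ a small constant, the denominator in \eqref{eqn:step} has modulus at least $1/2$ there, for every parameter $\delta\in[0,\eps]$ in place of $\eps$. On this event $\delta\mapsto F(V^\delta)$ is smooth on $[0,\eps]$ and its first four derivatives are bounded by $C_FZ^{C_F}$. Hence
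\[
F(V^\eps)=F(V)+\eps T_1+\eps^2T_2+\eps^3T_3+O(\eps^4Z^{C_F}).
\]
Each $T_j$ is a finite sum of terms of the form
\[
(\text{a derivative of $\phi$ of positive order at the jet of $V$})\times(\text{a polynomial in the jets of $V$ and $\tV$}).
\]
The complementary event has probability $O(\eps^8)$, so by Cauchy--Schwarz it contributes $O(\eps^4)$ to the expectation of every term.

Set $\cL_jF(V)=\ee T_j$. By \eqref{eqn:cumulant} this is a sum of derivatives of $\phi$ times polynomials in the jet of $V$. It thus belongs to $\cC$ and has the stated vanishing property. Finally, $\partial_\eps V^\eps|_{\eps=0}=V'-\tV'$ is centered, so $\ee T_1=0$.
\end{proof}

\subsection{Existence}

We begin with the kernels. The replacement argument is isolated as Lemma \ref{lem:replace} in Appendix \ref{app:replace}, since we use it twice.

\begin{proof}[Proof of Proposition \ref{prop:exist}(i)]
By Lemmas \ref{lem:commute} and \ref{lem:expand}, $\Psi(B,F)=Q_BF(V)$ satisfies the hypothesis of Lemma \ref{lem:replace} with $q=2$ and $\cL=\cL_2$, uniformly in $V$.

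Let $B_N\to\eta$ in $\Gamma$. Split $B_N$ into its $J$ largest elements $\eps_{N,1},\dots,\eps_{N,J}$, padded by zeros if needed, and the remainder $B_N^J$. Then $p_2(B_N^J)$ converges as $N\to\infty$, and $p_3(B_N^J)\le p_2(B_N)^{3/2}J^{-1/2}$. We exchange the remainders using \eqref{eqn:rep2}, and then the large elements one at a time. For $F\in\cC$ this gives
\[
\limsup_{N,N'\to\infty}\|Q_{B_N}F-Q_{B_{N'}}F\|\le CJ^{-1/2}+\limsup_{N,N'\to\infty}\sum_{k\le J}\|Q_{\eps_{N,k}}F-Q_{\eps_{N',k}}F\|.
\]
The last term vanishes by Lemma \ref{lem:feller}, and $J$ is arbitrary. So $Q_{B_N}F$ converges for $F\in\cC$, and by density for $F\in C_0(\cH)$. As this holds along every sequence of finite parameters converging in $\Gamma$, the limits form a continuous extension. They are positive contractions of $C_0(\cH)$, and so are given by sub-Markov kernels.
\end{proof}

Write $D_t=Q_{(t,0)}$. It commutes with the $Q_\eps$ and with translations. Passing to the limit in \eqref{eqn:rep1} gives
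\begin{equation}\label{eqn:Dexp}
\|D_tF-F-t\cL_2F\|\le C_Ft^2,\qquad F\in\cC.
\end{equation}
The next lemma says that $D_t$ acts deterministically on linear states. It is the source of the cancellation at order $\eps^2$.

\begin{lem}\label{lem:heat}
For $0<t<\tau$, $d\in\rr$ and $F\in C_0(\cH)$ we have $D_tF(L_{\tau,d})=F(L_{\tau-t,d})$.
\end{lem}

\begin{proof}
By translation we may take $d=0$. Let $B$ consist of $M$ copies of $\sqrt{t/M}$, so that $Q_BF\to D_tF$ as $M\to\infty$. The law obtained by applying $Q_B$ to $L_{\tau,0}$ is that of $V^{(M)}$ for $A=0$, $\sigma=\tau^{-1/2}$ and $u=h\sqrt M$, where $h=\sqrt{\tau/t}>1$. By \eqref{eqn:Vm},
\[
V^{(M)}(\zeta)=\sigma^2\zeta+\sigma\sqrt M\Big(\frac1h+m_M\Big(h+\frac1h+\frac{\sigma\zeta}{\sqrt M}\Big)\Big).
\]
We have $\msc(h+1/h)=-1/h$ and $\msc'(h+1/h)=1/(h^2-1)$. So by \eqref{eqn:lln}, $V^{(M)}(\zeta)$ converges in probability to $\sigma^2\zeta h^2/(h^2-1)=\zeta/(\tau-t)$ for each $\zeta\in\hh$. For Nevanlinna functions this implies locally uniform convergence in probability.
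\end{proof}

We can now construct $\mu_\omega$, for the moment as a measure of mass at most one.

\begin{prop}\label{prop:vague}
The laws $\mu_{\kappa,B}$ extend uniquely to a vaguely continuous family of sub-probability measures $\mu_\omega$, $\omega\in\Omega$. For $F\in\cC$, $d\in\rr$ and $\omega=(\kappa,s,\eps)$ with $\kappa>0$,
\begin{equation}\label{eqn:local}
\Big|\int F(V(\cdot+d))\,\mu_\omega(\dd V)-F(L_{\kappa,d})-s\,\cL_3F(L_{\kappa,d})\Big|\le C_F\,s^{4/3}.
\end{equation}
\end{prop}

\begin{proof}
Fix $\kappa>0$ and $d$, and set $\Psi(B,F)=Q_BF(L_{\tau,d})$ with $\tau=\kappa+p_2(B)$. Let $0<\delta\le1$. By Lemmas \ref{lem:commute} and \ref{lem:heat},
\[
\Psi(B\cup\{\delta\},F)=(Q_BQ_\delta F)(L_{\tau+\delta^2,d}),\qquad \Psi(B,F)=(Q_BD_{\delta^2}F)(L_{\tau+\delta^2,d}).
\]
Therefore, using \eqref{eqn:expand}, and \eqref{eqn:Dexp} for both $F$ and $\cL_3F$,
\[
\big|\Psi(B\cup\{\delta\},F)-\Psi(B,F)-\delta^3\Psi(B,\cL_3F)\big|\le\|Q_\delta F-D_{\delta^2}F-\delta^3D_{\delta^2}\cL_3F\|\le C_F\delta^4 .
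\]
So Lemma \ref{lem:replace} applies with $q=3$, uniformly in $\kappa$ and $d$. Its first conclusion with $B_0=\emptyset$ is \eqref{eqn:local} for finite parameters. Its second conclusion is
\begin{equation}\label{eqn:cubic}
|\mu_{\kappa,B_0\cup B}F-\mu_{\kappa,B_0\cup B'}F|\le C_F\big(|p_3(B)-p_3(B')|+p_4(B)+p_4(B')\big).
\end{equation}

We need two more continuity estimates. Lemma \ref{lem:heat} gives $\mu_{\kappa,B}=\mu_{\kappa+t,B}D_t$ for every finite parameter $(\kappa,B)$, including those with $\kappa=0$. Hence by \eqref{eqn:Dexp},
\begin{equation}\label{eqn:kappa}
|\mu_{\kappa,B}F-\mu_{\kappa',B}F|\le C_F|\kappa-\kappa'| .
\end{equation}
Combining the same identity with $\mu_{\kappa,B\cup\{\delta\}}=\mu_{\kappa+\delta^2,B}Q_\delta$, we get for $\kappa>0$ and $\delta,\delta'\ge0$,
\begin{equation}\label{eqn:atom}
|\mu_{\kappa,B\cup\{\delta\}}F-\mu_{\kappa,B\cup\{\delta'\}}F|\le\|Q_\delta F-Q_{\delta'}F\|+C_F|\delta^2-\delta'^2| .
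\end{equation}

Now let $(\kappa_N,B_N)\to\omega$. By \eqref{eqn:kappa} we may replace all $\kappa_N$ by one positive number, at an arbitrarily small asymptotic cost. Split off the $J$ largest elements of $B_N$ as before. Then $p_3(B_N^J)$ converges and $p_4(B_N^J)\le p_3(B_N)^{4/3}J^{-1/3}$. Estimates \eqref{eqn:cubic} and \eqref{eqn:atom} show that $\mu_{\kappa_N,B_N}F$ is a Cauchy sequence. This gives the vaguely continuous extension, and \eqref{eqn:local} passes to the limit.
\end{proof}

\section{Pre-limiting process}\label{sec:prelimit}

It remains to show that no mass is lost in the limit and that no particle escapes to $+\infty$. Both follow from \eqref{eqn:local} and the freedom to choose $(u,\sigma)$.

\subsection{Change of normalization}

For $\omega=(\kappa,s,\eps)\in\Omega$ and $v\ge0$ define
\begin{equation}\label{eqn:X}
X_\omega(v)=\kappa v+\gamma v^2+\sum_k\frac{\eps_k^3v^2}{1+\eps_kv}=\kappa v+sv^2-\sum_k\frac{\eps_k^4v^3}{1+\eps_kv}.
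\end{equation}
The second formula shows that $X=X_\omega$ and its derivatives are continuous in $\omega$. From the first,
\begin{equation}\label{eqn:X2}
\frac{X''(v)}2=\gamma+\sum_k\frac{\eps_k^3}{(1+\eps_kv)^3},\qquad X'(\infty)=\begin{cases}\kappa+\sum_k\eps_k^2,&\gamma=0,\\ \infty,&\gamma>0.\end{cases}
\end{equation}
Thus $X''$ is nonnegative and nonincreasing, and $X'$ is positive and nondecreasing on $(0,\infty)$. Put
\[
\rho(v)=\rho_\omega(v)=\frac{X''(v)}{2X'(v)^{3/2}} .
\]
Then $\rho(v)\to0$ as $v\to\infty$, because either $X'(v)\to\infty$ or $X''(v)\to0$.

\begin{lem}\label{lem:recenter}
Let $\omega$ be a finite parameter, let $V$ have law $\mu_\omega$, and let $v\ge0$ and $\ell>0$. Then
\[
V_{v,\ell}(\zeta):=\ell\,\big(V(X(v)+\ell\zeta)-v\big)
\]
has law $\mu_{\omega'}$, where $\kappa'=X'(v)/\ell^2$, $s'=X''(v)/(2\ell^3)$ and $\eps_k'=\eps_k/(\ell(1+\eps_kv))$.
\end{lem}

\begin{proof}
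Realize $V$ as $V^{(n)}$ for a corners process, and replace $(u,\sigma)$ by $(u+v/\sigma,\sigma\ell)$. By \eqref{eqn:scaling}, $\eps_k$ becomes $\eps_k'$. Since
\[
X(v)=\sigma^{-2}v+\sum_k\Big(\frac{\eps_k}{1+\eps_kv}-\eps_k\Big),
\]
the center $E_n$ becomes $E_n+\sigma X(v)$ and $\kappa$ becomes $\kappa'$. By \eqref{eqn:Vm}, $V^{(n)}$ becomes $V_{v,\ell}$.
\end{proof}

We abbreviate $W_v=V_{v,\ell}$ for the choice $\ell=X'(v)^{1/2}$. Its parameters are $\kappa'=1$ and $s'=\rho(v)$.

\subsection{Tightness}

\begin{prop}\label{prop:tight}
Let $\omega$ be a finite parameter and let $R\ge0$ satisfy $X'(R)>0$. Under $\mu_\omega$,
\begin{align}
\pp\big[|W_R(\ii)-\ii|>\tfrac18\ \text{ or }\ |W_R'(\ii)-1|>\tfrac18\big]&\le C\rho(R)^{4/3},\label{eqn:tight1}\\
\pp\big[x_1\ge X(R)-X'(R)^{1/2}\big]&\le C\rho(R)^{1/3},\label{eqn:tight2}
\end{align}
where $C$ depends only on $\beta$.
\end{prop}

\begin{proof}
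Take $F(V)=\phi(V(\ii),V'(\ii))$, where $0\le\phi\le1$ equals $1$ near $(\ii,1)$ and vanishes unless both arguments are within $1/8$ of these values. Then $F(\id)=1$, and $\cL_3F(\id)=0$ by Lemma \ref{lem:expand}. So \eqref{eqn:local} gives $\ee F(W_R)\ge1-C\rho(R)^{4/3}$, which proves \eqref{eqn:tight1}.

Any $W\in\cH$ with poles $y_i$ satisfies
\[
\Im W(\ii)-\Re W'(\ii)=\sum_i\frac{2}{(1+y_i^2)^2},
\]
and this is at least $1/2$ if there is a pole in $[-1,1]$. Let $\mathcal E_v$ be the event that $V$ has a pole within distance $X'(v)^{1/2}$ of $X(v)$. By \eqref{eqn:tight1}, $\pp[\mathcal E_v]\le C\rho(v)^{4/3}$ for all $v\ge R$.

Suppose that $x_1\ge X(R)$, say $x_1=X(v_0)$ with $v_0\ge R$. Choose $v_1$ with $\int_{v_0}^{v_1}X'(v)^{1/2}\dd v=1$. For $v\in[v_0,v_1]$, monotonicity of $X'$ gives $0\le X(v)-x_1\le X'(v)^{1/2}$, so that $\mathcal E_v$ occurs. Hence
\[
\mathbf 1_{\{x_1\ge X(R)\}}\le\int_R^\infty\mathbf 1_{\mathcal E_v}X'(v)^{1/2}\,\dd v.
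\]
Taking expectations and using that $X''$ is nonincreasing,
\[
\pp[x_1\ge X(R)]\le C\int_R^\infty\frac{(X''(v)/2)^{4/3}}{X'(v)^{3/2}}\,\dd v\le C\Big(\frac{X''(R)}{2}\Big)^{1/3}\int_R^\infty\frac{X''(v)}{2X'(v)^{3/2}}\,\dd v\le C\rho(R)^{1/3}.
\]
Adding $\pp[\mathcal E_R]$ proves \eqref{eqn:tight2} when $\rho(R)\le1$. Otherwise the bound is trivial.
\end{proof}

\begin{cor}\label{cor:tight}
If finite parameters $\omega_N$ converge to $\omega\in\Omega$, then the laws $\mu_{\omega_N}$ are tight on $\cH$, and $\max(x_1,0)$ is tight under them.
\end{cor}

\begin{proof}
Fix $R>0$ with $\rho_\omega(R)$ as small as we please. The numbers $\rho_{\omega_N}(R)$, $X_{\omega_N}(R)$ and $X'_{\omega_N}(R)$ converge to their values at $\omega$. The second claim follows from \eqref{eqn:tight2}. Outside the event in \eqref{eqn:tight1}, $V$ is bounded at the point $X_{\omega_N}(R)+\ii X'_{\omega_N}(R)^{1/2}$. These points stay in a compact subset of $\hh$, so $V(\ii)$ is bounded by \eqref{eqn:nev}.
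\end{proof}

It follows that every $\mu_\omega$ is a probability measure, so that vague continuity is weak continuity. This proves Proposition \ref{prop:exist}(ii), and Lemma \ref{lem:recenter} extends to all $\omega\in\Omega$ by continuity. The set of states with a pole in $(y,\infty)$ is open. So Corollary \ref{cor:tight} also shows that the poles are bounded above under $\mu_\omega$. In particular $V$ is analytic and nondecreasing on a real half line $(x_1,\infty)$.

\begin{lem}\label{lem:infinity}
Under $\mu_\omega$, as $v\to\infty$,
\begin{equation}\label{eqn:infinity}
V(X(v))=v+o_\pp(1)\,X'(v)^{-1/2}.
\end{equation}
Moreover, the coefficient $b$ in \eqref{eqn:state} equals $1/X'(\infty)$ almost surely.
\end{lem}

\begin{proof}
By \eqref{eqn:local} and $\rho(v)\to0$, we have $W_v\to\id$ in probability. The maps $W\mapsto W(0)$ and $W\mapsto W'(0)$ are continuous at $\id$, since nearby states have no poles in $[-1,1]$. Thus $W_v(0)\to0$, which is \eqref{eqn:infinity}, and $W_v'(0)=X'(v)V'(X(v))\to1$. Finally, $V'(y)=b+\sum_i(y-x_i)^{-2}\to b$ as $y\to+\infty$.
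\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}(iii)]
Only the number of poles remains to be found. If $X'(\infty)=\infty$, then $b=0$ and $V(y)\to\infty$ as $y\to\infty$, by Lemma \ref{lem:infinity}. This is impossible with finitely many poles. By \eqref{eqn:X2}, this case occurs exactly when $\gamma>0$ or $\sum_k\eps_k^2=\infty$.

If $\gamma=0$ and finitely many $\eps_k$ are nonzero, then $\omega$ is a finite parameter and the claim is clear.

In the remaining case $X'(\infty)<\infty$ and all $\eps_k>0$. For each $J$, continuity gives $\mu_\omega=\mu_{\omega'}Q_{\eps_1}\cdots Q_{\eps_J}$, where $\omega'$ is obtained by deleting $\eps_1,\dots,\eps_J$, adding their squares to $\kappa$ and subtracting their cubes from $s$. Under $\mu_{\omega'}$ we have $b>0$. If a state has $b>0$ and finitely many poles, one step preserves $b$ and adds a pole. If it has infinitely many poles, so does the next state, because $1+\eps\tV$ vanishes between any two distinct consecutive poles. Thus there are at least $J$ poles under $\mu_\omega$, for every $J$.
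\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Level $n_j$ has law $\mu_{\omega_{N,j}}$, where $\omega_{N,j}=(\kappa_{n_j},B_0\cup\dots\cup B_j)$. These parameters converge coordinatewise, since convergence of $B_l$ in $\Gamma$ implies that of $p_2(B_l)$ and $p_3(B_l)$. Their limit cannot have $\kappa=s=0$. Indeed, $\kappa_{n_j}\ge\sum_{l>j}p_2(B_l)$, so $\kappa=s=0$ would force $\sum_{k\le n}\eps_k^3\to0$. Hence Corollary \ref{cor:tight} applies to each level.

For $F_0,\dots,F_r\in C_0(\cH)$, the Markov property gives
\[
\ee\prod_{j=0}^rF_j(V^{(n_j)})=\mu_{\kappa_{n_0},B_0}\Big(F_0\,Q_{B_1}\big(F_1\,Q_{B_2}(\cdots F_{r-1}\,Q_{B_r}F_r)\big)\Big).
\]
By Proposition \ref{prop:exist}, the right side converges to the same expression with $\mu_\omega$ and $Q_{\eta_1},\dots,Q_{\eta_r}$. Since each level is tight, the limit has total mass one, and $(V^{(n_j)})_j$ converges in law to $(V_j)_j$.

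The variables $\max(x_1^{(n_j)},0)$ are also tight. Passing to a subsequence and using Skorokhod's representation, we may assume that they and the $V^{(n_j)}$ converge almost surely. The poles at each level then converge vaguely and are bounded above uniformly in $N$. This implies convergence of the ordered poles in $[-\infty,\infty)$. \qed

\begin{proof}[Proof of Corollary \ref{cor:all}]
Here $\kappa_n=0$, $\sum_{k\le n}\eps_k^3=1$ and $\kappa_{n_j}=\sum_{l>j}p_2(B_l)$. Pass to a subsequence along which, for every $l$, the sorted elements of $B_l$ and $p_3(B_l)$ converge, and $p_2(B_l)$ converges in $[0,\infty]$. Let $j_*$ be the smallest $j$ for which $\kappa_{n_j}$ stays bounded. The argument at the start of this section shows that the limiting parameter of level $n_{j_*}$ lies in $\Omega$. So Theorem \ref{thm:main} applies to the levels $n_{j_*},\dots,n_r$.

For $j<j_*$ we have $\kappa_{n_j}\to\infty$, and \eqref{eqn:tight2} with $R=0$ gives
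\[
\pp\big[x_1^{(n_j)}\ge-\kappa_{n_j}^{1/2}\big]\le C\kappa_{n_j}^{-1/2}\to0.
\]
The top level has $s=1$, so its limit has at least one pole by Proposition \ref{prop:exist}(iii).
\end{proof}

\section{Proof of Theorem \ref{thm:airy}}

We use the canonical normalization, in which \eqref{eqn:lindeberg} says that $\max_k\eps_k\to0$. If this holds, the parameters converge to $(0,1,0)$. They do so in particular when $A=0$ and $n\to\infty$. Hence the poles under $\mu_{(0,1,0)}$ form the Airy$_\beta$ point process, and sufficiency follows from Theorem \ref{thm:main} with $r=0$.

Conversely, suppose that $x_i'=(\lambda_i^{(n)}-E')/\sigma'$ converges to the Airy$_\beta$ point process but \eqref{eqn:lindeberg} fails. Along a subsequence the parameters converge to some $\omega=(0,1,\eps)$ with $\eps_1>0$. Write $x_i^{(n)}=\alpha_Nx_i'+y_N$. Both $x_1^{(n)}$ and $x_1'$ have finite limits and the second limit is not constant, so $\alpha_N$ and $y_N$ are bounded. We may assume that they converge to $\alpha$ and $y_0$. Since poles are locally finite, $\alpha>0$. Thus the poles under $\mu_\omega$ are distributed as the image of the Airy$_\beta$ point process under $x\mapsto\alpha x+y_0$. Write $X=X_\omega$. We derive a contradiction in each of two cases.

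\medskip\noindent{\bf Case 1: $X'(\infty)<\infty$.} Then $\gamma=0$ and $\tau=\sum_k\eps_k^2<\infty$. The finite parameters $(0,\{\eps_1,\dots,\eps_J\})$ converge to $\omega$ as $J\to\infty$, and they come from corners processes with $\sigma^{-2}\le\tau$. By Lemma \ref{lem:conc} their top particles satisfy
\[
\pp[x_1>\mathrm{med}(x_1)+y]\le\e^{-\theta y^2/(2\tau)}.
\]
These top particles converge in law by Theorem \ref{thm:main}, so the medians are bounded. Therefore $x_1$ has a Gaussian upper tail bound under $\mu_\omega$, contradicting \eqref{eqn:TWtail}.

\medskip\noindent{\bf Case 2: $X'(\infty)=\infty$.} By Lemma \ref{lem:recenter} with $v=0$ and $\ell=1/\alpha$, the poles under $\mu_{(0,\alpha^3,0)}$ are $\alpha$ times the Airy$_\beta$ point process. So we can couple $V\sim\mu_\omega$ and $U\sim\mu_{(0,\alpha^3,0)}$ in such a way that $V$ and $U(\cdot-y_0)$ have the same poles. Both have $b=0$ by Lemma \ref{lem:infinity}. Hence $V=U(\cdot-y_0)+c$ for a real random variable $c$. By \eqref{eqn:infinity},
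\[
c=X^{-1}(y)-\sqrt{(y-y_0)/\alpha^3}+o_\pp(1),\qquad y\to\infty.
\]
It follows that $c$ is deterministic and that $X(v)/v^2\to\alpha^3$. By \eqref{eqn:X}, $\gamma=\alpha^3>0$. Set
\[
h(v)=X(v)-y_0-\gamma(v-c)^2.
\]
We claim that $h(v)=o(1/v)$ as $v\to\infty$.

For large $v$, let $\ell=X'(v)^{1/2}$ and $d=h(v)/\ell$. Then $W_v=U_{v-c,\ell}(\cdot+d)$. By Lemma \ref{lem:recenter}, $U_{v-c,\ell}$ has parameter $(\hat\kappa,\hat\rho,0)$, where
\[
\hat\kappa=2\gamma(v-c)/\ell^2,\qquad \hat\rho=\gamma/\ell^3.
\]
By \eqref{eqn:X2}, $X''(v)\to2\gamma$. So $\hat\kappa\to1$, $\rho=\rho(v)$ is of order $v^{-3/2}$, and $\hat\rho/\rho\to1$. Applying \eqref{eqn:local} to both descriptions of $W_v$, we find for every $F\in\cC$ that
\begin{equation}\label{eqn:compare}
F(\id)+\rho\,\cL_3F(\id)=F(L_{\hat\kappa,d})+\hat\rho\,\cL_3F(L_{\hat\kappa,d})+O(\rho^{4/3}).
\end{equation}
In particular $F(L_{\hat\kappa,d})\to F(\id)$ for all $F\in\cC$, so $L_{\hat\kappa,d}\to\id$. By continuity of $\cL_3F$, \eqref{eqn:compare} then improves to $F(L_{\hat\kappa,d})-F(\id)=o(\rho)$. Taking $F(V)=\Re V(\ii)$ near $\id$ gives $d/\hat\kappa=o(\rho)$. Thus $h(v)=\ell d=o(1/v)$, as claimed.

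On the other hand, \eqref{eqn:X2} gives $h''(v)\ge2\eps_1^3/(1+\eps_1v)^3$. The function $h(v)-\eps_1/(1+\eps_1v)$ is therefore convex and tends to $0$ at infinity, so it is nonnegative. This contradicts $h(v)=o(1/v)$. \qed

\appendix

\section{Properties of the transition kernels}\label{app:prelim}

\subsection{Proof of Lemma \ref{lem:feller}}

Let $V_N\to V$ in $\cH$ and $\eps_N\to\eps$. By \eqref{eqn:cumulant}, all moments of the jet of $\tV_N$ converge to those of the jet of $\tV$. Each coordinate of the latter has a finite exponential moment, so these moments determine its law. The $\tV_N$ are tight by \eqref{eqn:nev}, and a holomorphic function is determined by its jet. Hence $\tV_N\to\tV$ in law.

If $1+\eps\tV$ is not identically zero, it has no zeros in $\hh$. In that case $V_N^{\eps_N}\to V^\eps$ in law by the continuous mapping theorem.

The only exception is when $\eps>0$ and $V$ is the constant $-1/\eps$. Then $y_N=\Im V_N(\ii)\to0$. We may assume that $0<y_N<1/2$, so that all poles of $V_N$ have $|x_i|>1$. Up to a constant, $\Re\tV_N(\ii)$ equals $\sqrt b\,g+\sum_ic_i(z_i-1)$ with $c_i=x_i/(1+x_i^2)$, and $b+\sum_ic_i^2\ge y_N/2$. The modulus of its characteristic function at $t$ is
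\[
\e^{-bt^2/(2\theta)}\prod_i\Big(1+\frac{t^2c_i^2}{\theta^2}\Big)^{-\theta/2}\le\Big(1+\frac{t^2y_N}{2\theta^2}\Big)^{-\theta/2}.
\]
Esseen's concentration inequality now gives
\[
\pp\big[|\eps_N^{-1}+\tV_N(\ii)|\le y_N^{3/4}\big]\le C\int_{-1}^1\Big(1+\frac{t^2}{2\theta^2y_N^{1/2}}\Big)^{-\theta/2}\dd t\longrightarrow0 .
\]
Also $\ee\Im\tV_N(\ii)=y_N$. By \eqref{eqn:nev}, $\tV_N'/(\eps_N^{-1}+\tV_N)$ tends to zero in probability, uniformly on compact sets. So again $V_N^{\eps_N}\to V=V^\eps$.

For $V\in\cH_0$ we have $V^\eps\in\cH_0$, by the computation following \eqref{eqn:Vm}. Since $\cH_0$ is dense and $\cH$ is closed, $V^\eps\in\cH$ almost surely for every $V\in\cH$.

The bound \eqref{eqn:bounded} holds for all $\eps\ge0$. Together with \eqref{eqn:nev} it shows, for $F\in C_0(\cH)$, that $Q_\eps F(V)\to0$ as $|V(\ii)|\to\infty$, locally uniformly in $\eps$. With joint continuity this proves the last claim. \qed

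\subsection{Proof of Lemma \ref{lem:commute}}\label{app:commute}

Commutation with translations is clear from \eqref{eqn:step}. We may therefore ignore the shifts by $\eps$. By Lemma \ref{lem:feller}, it suffices to treat a dense set of states in $\cH_0$. For such a state, rescaling by $\sqrt b$ turns $1+\eps\tV=0$ into \eqref{eqn:secular}. So we must show that, for almost every starting configuration $\lambda$ with $m\ge1$ points, the law after two steps of \eqref{eqn:secular} with parameters $a,a'$ is symmetric in $(a,a')$.

Write $|\lambda|=\sum_i\lambda_i$ and let $\Delta$ be the Vandermonde product. Let $\pi_m$ be the G$\beta$E density, proportional to $\Delta(\lambda)^\beta\e^{-\theta\sum\lambda_i^2/2}$. Let
\[
\Lambda(\lambda',\lambda)\propto\Delta(\lambda)\Delta(\lambda')^{1-\beta}\prod_{i,j}|\lambda'_i-\lambda_j|^{\theta-1}
\]
be the Dixon--Anderson probability density on the $\lambda$ that interlace $\lambda'$. One step from $\lambda$ to $\lambda'$ has density
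\begin{equation}\label{eqn:density}
\frac{\pi_{m+1}(\lambda')}{\pi_m(\lambda)}\,\Lambda(\lambda',\lambda)\,\e^{\theta a(|\lambda'|-|\lambda|)-\theta a^2/2}.
\end{equation}
For $a=0$ this is \cite[Proposition 4.3.2]{For}. The general case follows because $|\lambda'|-|\lambda|=a+g$; see also \cite{PX}.

The multivariate Bessel function is defined recursively by $\cB_\lambda(y)=\e^{\lambda y}$ for $m=1$ and
\[
\cB_{\lambda'}(y_1,\dots,y_{m+1})=\int\Lambda(\lambda',\lambda)\,\e^{y_{m+1}(|\lambda'|-|\lambda|)}\,\cB_\lambda(y_1,\dots,y_m)\,\dd\lambda .
\]
It has an everywhere convergent expansion $\cB_\lambda(y)=\sum_\varkappa c_\varkappa P_\varkappa(\lambda)P_\varkappa(y)$ in Jack polynomials, over partitions with at most $m$ parts, with all $c_\varkappa>0$; see \cite[Section 4]{OO} and \cite[Section 3.1]{PX}. In particular it is symmetric in $y$.

By \eqref{eqn:density}, the two-step density from $\lambda$ to $\lambda''$ is a factor symmetric in $(a,a')$ times
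\[
K_{a,a'}(\lambda'',\lambda)=\int\Lambda(\lambda'',\lambda')\Lambda(\lambda',\lambda)\,\e^{\theta a(|\lambda'|-|\lambda|)+\theta a'(|\lambda''|-|\lambda'|)}\,\dd\lambda'.
\]
Now $\int K_{a,a'}(\lambda'',\lambda)\cB_\lambda(y)\,\dd\lambda=\cB_{\lambda''}(y,\theta a,\theta a')$ is symmetric in $(a,a')$. Hence the compactly supported signed measure $(K_{a,a'}-K_{a',a})(\lambda'',\lambda)\,\dd\lambda$ on ordered tuples annihilates $\cB_\lambda(y)$ for every $y$. By the Jack expansion it annihilates every symmetric polynomial, and so it is zero. \qed

\subsection{Proof of Lemma \ref{lem:conc}}

Iterating \eqref{eqn:density}, level $n$ has density $\pi_n(\lambda)\cB_\lambda(\theta a)\e^{-\theta\sum a_k^2/2}$. This is the density at time $1$ of Dyson Brownian motion
\[
\dd\lambda_i=\theta^{-1/2}\dd w_i+\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j}
\]
started from the ordered $a_k$; see \cite[(23)]{GXZ} and \cite[Section 3.2]{PX}. For every $\beta>0$ this equation has a unique ordered strong solution \cite{CL}. Its drift is minus the gradient of the convex function $-\sum_{i<j}\log(\lambda_i-\lambda_j)$.

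Let $\lambda^f$ be the solution driven by $w+f$, for a Cameron--Martin path $f$. By convexity, $\frac{\dd}{\dd t}\|\lambda^f-\lambda\|_2\le\theta^{-1/2}\|\dot f(t)\|_2$. So $\lambda_1$ at time $1$ is $\theta^{-1/2}$-Lipschitz in Cameron--Martin directions. The claim follows from Gaussian concentration on Wiener space \cite{Led}. \qed

\section{Deterministic lemma}\label{app:replace}

\begin{lem}\label{lem:replace}
Let $q\ge2$ and $\cL:\cC\to\cC$. Let $\Psi(B,F)$ be defined for finite multisets $B\subset(0,\infty)$ and $F\in\cC$. Suppose that $|\Psi(B,F)|\le\|F\|$ and that
\begin{equation}\label{eqn:rep0}
|\Psi(B\cup\{\delta\},F)-\Psi(B,F)-\delta^q\Psi(B,\cL F)|\le C_F\delta^{q+1}
\end{equation}
for all $B$, $F$ and $0<\delta\le1$. Then for all $B_0,B,B'$,
\begin{align}
|\Psi(B_0\cup B,F)-\Psi(B_0,F)-p_q(B)\Psi(B_0,\cL F)|&\le C\big(p_{q+1}(B)+p_q(B)^2\big),\label{eqn:rep1}\\
|\Psi(B_0\cup B,F)-\Psi(B_0\cup B',F)|&\le C\big(|p_q(B)-p_q(B')|+p_{q+1}(B)+p_{q+1}(B')\big).\label{eqn:rep2}
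\end{align}
The left side of \eqref{eqn:rep1} is also at most $Cp_q(B)^{1+1/q}$. The constant $C$ depends only on $C_F$, $C_{\cL F}$ and the norms of $F$, $\cL F$ and $\cL^2F$.
\end{lem}

\begin{proof}
Since $\Psi$ is bounded, \eqref{eqn:rep0} holds for all $\delta>0$ with a larger constant, and adding an element $\delta$ changes $\Psi$ by at most $C\delta^q$. Summing over the elements of $B$,
\begin{equation}\label{eqn:rep3}
|\Psi(B_0\cup B,F)-\Psi(B_0,F)|\le Cp_q(B).
\end{equation}
Now sum \eqref{eqn:rep0} over the elements of $B$, and use \eqref{eqn:rep3} for $\cL F$ to replace each intermediate multiset by $B_0$. This proves \eqref{eqn:rep1}. The bound $Cp_q^{1+1/q}$ follows when $p_q\le1$, because $p_{q+1}\le p_q^{1+1/q}$. It is trivial when $p_q>1$.

For \eqref{eqn:rep2}, fix a small $\delta_0>0$. Replace one element $\delta$ by $\lfloor(\delta/\delta_0)^q\rfloor$ copies of $\delta_0$, keeping all other elements fixed. Apply the bound just proved to $\{\delta\}$ and to the multiset of copies. It shows that $\Psi$ changes by at most $C(\delta^{q+1}+\delta_0^q)$.

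Do this for every element of $B$ and of $B'$. The two resulting multisets consist of copies of $\delta_0$, so one contains the other. Their values of $p_q$ differ by at most $|p_q(B)-p_q(B')|+(\#B+\#B')\delta_0^q$. Apply \eqref{eqn:rep3} to their difference and let $\delta_0\to0$.
\end{proof}

\end{document}
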